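\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dif}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

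\begin{document}

\title[Non-unique ergodicity in the full subcritical regime]{Non-unique Ergodicity for the 2D and 3D Stochastic Navier--Stokes Equations in the Full Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many ergodic stationary solutions to the Navier--Stokes equations on $\T^d$, $d=2,3$,
\[
\dif u+\Div(u\otimes u)\dif t+\nabla p\,\dif t=\Delta u\,\dif t+(-\Delta)^{\fa/2}\dif B_t,\qquad \Div u=0,
\]
where $\partial_tB$ is space-time white noise, for every $0\le\fa<2-\frac d2$. This is the whole subcritical range. It includes the three dimensional equations with space-time white noise, and in two dimensions it extends the range $\fa<\frac13$ of L\"u and Zhu to $\fa<1$. The solutions are probabilistically strong and mixing, and infinitely many of them are non-Gaussian. After subtraction of an explicit polynomial in the noise, they have locally finite space-time energy and are dense among stationary adapted processes. The proof combines a renormalization group estimate with a convex integration scheme in which every iterate is stationary.
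\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stochastic Navier--Stokes system on $\T^d=\R^d/\mathbb Z^d$, $d\in\{2,3\}$,
\begin{equation}\label{NS}
\dif u+\Div(u\otimes u)\dif t+\nabla p\,\dif t=\Delta u\,\dif t+(-\Delta)^{\fa/2}\dif B_t,\qquad \Div u=0.
\end{equation}
The unknowns are the velocity $u$ and the pressure $p$, and $B$ is a two-sided cylindrical Wiener process on the divergence-free, mean-zero fields in $L^2$. The solution of the linear equation has spatial regularity just below $-s$, where
\[
s:=\fa+\tfrac d2-1 .
\]
For $\fa\ge0$ the product $u\otimes u$ therefore has no classical meaning. The system is subcritical in the sense of \cite{Hai14} exactly when $s<1$. We assume throughout that $0\le \fa<2-\frac d2$, so that $s\in[0,1)$.

For $d=2$ and $\fa=0$ there is a Gaussian invariant measure, which Da Prato and Debussche \cite{DPD02} used to construct global solutions. Hairer and Rosati \cite{HR24} proved global well-posedness without using this measure, and non-uniqueness in a larger class was shown in \cite{LZ23}. The work closest to ours is that of L\"u and Zhu \cite{LZ24}. They obtained infinitely many ergodic stationary solutions for $d=2$ and $\fa<\frac13$, the range in which it suffices to subtract the solution of the linear equation.

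For $d=3$ and $\fa=0$, Zhu and Zhu \cite{ZZ15} proved local well-posedness by means of regularity structures \cite{Hai14} and paracontrolled distributions \cite{GIP15}. Hofmanov\'a, Zhu and Zhu \cite{HZZ23} then constructed non-unique global solutions of the Cauchy problem. The existence of stationary solutions in this case is left open in \cite{LZ24}, where it is named as the main motivation. We know of no construction of stationary solutions to \eqref{NS} for $d=3$ and $\fa\geq0$, or for $d=2$ and $\fa\ge\frac13$. Here we treat all subcritical values of $\fa$ at once.

We use convex integration, which was brought to fluid dynamics in \cite{DLS09} and to the Navier--Stokes equations in \cite{BV19}. It led to non-unique ergodicity for trace-class noise in \cite{HZZ25}, and for singular surface quasi-geostrophic equations in \cite{HZZ22}. See \cite{DY26} for a recent survey of its use for singular SPDEs.

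\subsection{Main result}
We work on the canonical space $(\Omega,\cF,\mathbf P)$ of $B$. Let $\cF_t$ be the completed $\sigma$-algebra generated by the increments of $B$ before time $t$, and let $\theta_tB=B(\cdot+t)-B(t)$ be the shift. We write $\PP$ for the Helmholtz projection onto divergence-free, mean-zero fields.

Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put $N:=\lfloor 1/(1-s)\rfloor$. We decompose $u=Z+v$, where $Z:=Z^1+\dots+Z^N$ collects the terms of the perturbative expansion that are not expected to be functions:
\begin{equation}\label{defZ}
\begin{aligned}
Z^1(t)&=\int_{-\infty}^t\chi(t-r)e^{(t-r)\Delta}(-\Delta)^{\fa/2}\dif B_r,\\
Z^n(t)&=-\sum_{k+l=n}\int_{-\infty}^t\chi(t-r)e^{(t-r)\Delta}\PP\Div(Z^k\otimes Z^l)(r)\,\dif r,\qquad 2\le n\le N.
\end{aligned}
\end{equation}
These processes are constructed in Proposition \ref{prop:Z}. For $d=2$ and $\fa<\frac12$ we have $N=1$. For $d=3$ and $\fa=0$ we have $N=2$, as in \cite{HZZ23}.

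A \emph{mollifier} is an even Schwartz function $\rho$ on $\R^d$ with $\int\rho=1$. We write $\rho_\epsilon=\epsilon^{-d}\rho(\cdot/\epsilon)$ and $f_\epsilon=\rho_\epsilon*f$, and we interpret $\epsilon=0$ as no mollification.

\begin{definition}\label{def:sol}
A divergence-free, mean-zero, $(\cF_t)$-adapted process $u$ with paths in $C(\R;H^{-1})$ is a \emph{probabilistically strong, analytically weak solution} to \eqref{NS} if the following hold.
\begin{enumerate}
\item $u-Z\in L^2_{\rm loc}(\R;L^2)$ almost surely.
\item For every mollifier and every divergence-free $\psi\in C_c^\infty(\R\times\T^d;\R^d)$, we have in probability
\[
\lim_{\epsilon\to0}\int_\R\langle u_\epsilon\otimes u_\epsilon,\nabla\psi\rangle\dif t=-\int_\R\langle u,\partial_t\psi+\Delta\psi\rangle\dif t-\int_\R\langle(-\Delta)^{\fa/2}\psi,\dif B_t\rangle .
\]
\end{enumerate}
\end{definition}

No counterterm appears in (2), because the renormalization constants are constant matrices and the divergence annihilates them.

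\begin{definition}
A solution is \emph{stationary} if the law of $(u,B)$ is invariant under the shifts $(u,B)\mapsto(u(\cdot+t),\theta_tB)$. It is \emph{ergodic}, respectively \emph{mixing}, if this measure preserving flow is ergodic, respectively mixing.
\end{definition}

Fix $\beta\in(0,\frac13]$ with $\beta<(N+1)(1-s)-1$. The value $\beta=\frac13$ is allowed if $d=2$ and $\fa<\frac13$, and also if $d=3$ and $\fa=0$. Let $\cX$ be the Banach space of adapted, divergence-free, mean-zero processes $U$ which satisfy $U(t)=U(0)\circ\theta_t$, have continuous paths in $W^{\beta,6/5}$, and have finite norm
\[
\|U\|_\cX^2:=\E\sup_{t\in[0,1]}\|U(t)\|^2_{W^{\beta,6/5}} .
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $0\le\fa<2-\frac d2$.
\begin{enumerate}
\item For every $U\in\cX$ and $\aleph>0$ there is $v\in\cX$ with $\E\|v\|^2_{L^2([0,1];L^2)}<\infty$ and $\|v-U\|_\cX\le\aleph$ such that $u=Z+v$ is a probabilistically strong, stationary and mixing solution to \eqref{NS}.
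\item There are infinitely many such solutions, in particular infinitely many ergodic stationary solutions, for which the laws of $u(0)$ are pairwise different and none of these laws is Gaussian.
\item If $d=2$, $\fa<\frac13$ and $\beta=\frac13$, these solutions are ergodic stationary solutions in the sense of \cite[Definitions 1.2--1.4]{LZ24}.
\end{enumerate}
\end{theorem}

\begin{remark}
By (3), the theorem contains \cite[Theorem 1.5]{LZ24}. It also gives more in the range treated there. The solutions are functions of the past of the noise, they are mixing, their remainders are dense in $\cX$, and all Gaussian laws are excluded. As in \cite{LZ24}, stationarity refers to shifts of trajectories, and no Markov property is claimed. Outside the range of (3) the nonlinearity is defined by Definition \ref{def:sol}. We do not compare this definition with the paracontrolled one of \cite{HZZ23}.
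\end{remark}

The proof has three ingredients. The first is an estimate for stochastic objects of arbitrary order, obtained by integrating out one dyadic scale at a time. It follows the renormalization group approach of Kupiainen \cite{Kup16} and Duch \cite{Duc25}, and the smoothing operators and kernel norms are modelled on Duch's. We control fluctuations by the Gaussian Poincar\'e inequality, as in \cite{LOTT24}.

The second ingredient concerns the products of $Z$ with the unknown. In \cite{HZZ23,LZ23,LZ24} the unknown is split into an irregular part $v^1$ and a regular part, and $v^1$ is found by a fixed point argument. We keep the splitting but do not solve the linear equation for $v^1$ exactly. We build $v^1$ by an explicit recursion over scales, whose defect is integrable and can be added to the Reynolds stress. A perturbation concentrated at parabolic scale $2^{-J}$ has size about $2^{-J}$ in $L^1$, while the noise has size about $2^{Js}$ at that scale. The defect is thus small whenever $s<1$.

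The third ingredient is the convex integration step. We iterate in expectation, as in \cite{CDZ24,HZZ25}. We use a variant of the jets of \cite{BCV22}, with the temporal intermittency and the acceleration of Cheskidov and Luo \cite{CL22,CL23}. Their periodic time profiles would destroy stationarity, so we generate the profiles from the noise. Every iterate is then a stationary function of the noise, and no Krylov--Bogoliubov argument is needed.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{sec:pre} fixes notation. In Section \ref{sec:sto} we estimate the stochastic objects and derive the equation for $v$. Section \ref{sec:con} states the two propositions that drive the iteration and carries it out. They are proved in Sections \ref{sec:v1} and \ref{sec:it}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. The building blocks are constructed in Appendix \ref{app}.

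\section{Preliminaries}\label{sec:pre}

We write $\cL=\partial_t-\Delta$, $\zeta=(-\Delta)^{\fa/2}\partial_tB$ and $f\odot g=\frac12(f\otimes g+g\otimes f)$. For $y=(t,x)\in\R\times\T^d$ we put $|y|=|t|^{1/2}+|x|$, where $|x|$ is the distance to $0$ on the torus. We fix $\delta,\gamma,\kappa$ such that
\begin{equation}\label{par}
\delta<1-s,\qquad \beta<\beta_0:=(N+1)\delta-1,\qquad 1-\delta<\gamma<1,\qquad 0<8\kappa<\beta_0-\beta .
\end{equation}
Then $N\delta<1$ and $\beta_0<\delta<1$. The constants in $\lesssim$ may depend on these parameters.

\subsection{Function spaces and probabilistic elements}
A \emph{field} is a jointly measurable function $f(t,x,\omega)$ such that $f(0)$ is $\cF_0$-measurable and $f(t)=f(0)\circ\theta_t$. Thus fields are always stationary and adapted. A \emph{velocity field} is a divergence-free, mean-zero vector valued field. A \emph{stress} is a field with values in symmetric matrices. We set
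\[
\|f\|_{r,p}:=\|f(0)\|_{L^r(\Omega;L^p)},\qquad \|f\|_p:=\|f\|_{p,p},\qquad \nn{f}_p^2:=\E\sup_{t\in[0,1]}\|f(t)\|^2_{W^{\beta,p}},
\]
and we let $\LL^p$ be the space of fields with $\|f\|_p<\infty$. Note that $\|\cdot\|_\cX=\nn{\cdot}_{6/5}$ and that $\|f\|_2+\|f\|_\cX\lesssim\nn f_2$.

Space-time translations are strongly continuous isometries for $\|\cdot\|_{r,p}$ when $r,p<\infty$. Convolution with a finite measure supported in $\{t\ge0\}$ therefore maps fields to fields, with norm at most its total variation. A field is \emph{regular} if it is smooth and all its derivatives have finite norm $\|\cdot\|_{r,\infty}$ for all $r<\infty$. Regular velocity fields are dense in $\cX$: multiply $U(t)$ by $1\wedge(L/\|U(t)\|_{W^{\beta,6/5}})$ with $L$ large, and mollify in space and one-sidedly in time.

We use two standard facts about a random variable $X$ in the sum of the Wiener chaoses of order at most $n$ (see \cite[Chapter 1]{Nua06}). They are hypercontractivity and the Poincar\'e inequality:
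\begin{equation}\label{gauss}
\|X\|_{L^q(\Omega)}\le C_nq^{n/2}\|X\|_{L^2(\Omega)}\quad(q\ge2),\qquad \operatorname{Var}X\le\E\|DX\|^2_{L^2(\R\times\T^d)} .
\end{equation}
Here $D$ is the Malliavin derivative with respect to $\partial_tB$.

\subsection{Smoothing operators}
For $j\in\N_0$ define
\[
P_j=(1+4^{-j}\partial_t)^2(1-4^{-j}\Delta)^2,\qquad S_j=P_j^{-1},\qquad w_j(y)=(1+2^j|y|)^\gamma .
\]
We identify convolution operators with their kernels. The kernel $S_j$ is the product of $4^{2j}te^{-4^jt}\mathbf 1_{t>0}$ and a periodized Bessel kernel of order four. It is a probability density, and
\begin{equation}\label{Sj}
|S_j(y)|+2^{-j}|\nabla S_j(y)|+4^{-j}|\partial_tS_j(y)|\lesssim2^{j(d+2)}e^{-c2^j|y|}.
\end{equation}
Let $j\le i$ and $\vartheta=4^{j-i}$. For $A=\partial_t$ and for $A=-\Delta$ we have
\[
(1+4^{-i}A)(1+4^{-j}A)^{-1}=\vartheta+(1-\vartheta)(1+4^{-j}A)^{-1}.
\]
Hence $\pi_{j,i}:=P_iS_j$ is a probability measure supported in $\{t\ge0\}$, and
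\begin{equation}\label{pi}
S_j=\pi_{j,i}*S_i,\qquad P_i=\pi_{j,i}*P_j,\qquad \pi_{j,i}=(1-\vartheta)^4S_j+\pi',\qquad \int w_j\,\dif|\pi'|\lesssim\vartheta .
\end{equation}
For a field $f$, and for $\alpha\in\R$, $\alpha'\in[0,1]$ and $r,p\in(1,\infty)$, we have
\begin{equation}\label{emb}
\Big\|\sup_{t\in[0,1]}\|f(t)\|_{W^{\alpha+\alpha',p}}\Big\|_{L^r(\Omega)}\lesssim2^{j(\alpha'+2/r)}\|P_jf(0)\|_{L^r(\Omega;W^{\alpha,p})},
\end{equation}
and $f$ has continuous paths if the right hand side is finite. To see this, write $f=S_jP_jf$. The spatial factor of $S_j$ gains $\alpha'$ derivatives at the cost $2^{j\alpha'}$. The temporal factor is a probability density bounded by $C4^je^{-ct}$, and we apply Jensen's inequality to it.

Let $\LL^-$ be the Banach space of matrix valued distributions $\Pi$ with $S_0\Pi\in\LL^1$, taken modulo deterministic constant matrices. Its norm is $\|\Pi\|_-=\inf_C\|S_0\Pi-C\|_1$. Convergence in $\LL^-$ implies convergence in $L^1(\Omega)$ of the pairing with $\nabla\psi$, for every test function $\psi$.

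\subsection{Decomposition of the heat kernel}
Put $\chi_i(r)=\chi(4^ir)-\chi(4^{i+1}r)$, which is supported in $[4^{-i}/8,4^{-i}]$. Define
\begin{gather*}
K_iF(t)=-\int\chi_i(r)e^{r\Delta}\PP\Div F(t-r)\dif r,\qquad G_ih(t)=\int\chi_i(r)e^{r\Delta}(-\Delta)^{\fa/2}h(t-r)\dif r,\\
z_i=G_i\partial_tB,\qquad Q_iF(t)=-\int\partial_r[\chi(4^ir)]\,e^{r\Delta}F(t-r)\dif r .
\end{gather*}
We write $K_{\ge j}=\sum_{i\ge j}K_i$. The kernel $Q_i$ is a smooth approximation of the identity at scale $2^{-i}$, and the kernels $Q_iP_i$ and $Q_{i+1}P_i$ are bounded in $L^1$ uniformly in $i$. Differentiating in time gives
\begin{equation}\label{LK}
\cL K_i=-\PP\Div(Q_{i+1}-Q_i),\qquad \cL z_i=(Q_{i+1}-Q_i)\zeta .
\end{equation}

\begin{lemma}\label{lem:ker}
Let $P$ be a fixed polynomial in $4^{-i}\partial_t$ and $4^{-i}\Delta$. Uniformly in $i\geq0$ and $\epsilon\in[0,1]$,
\[
\|w_i\,P\rho_\epsilon*K_i\|_{L^1}\lesssim2^{-i},\qquad \|P\rho_\epsilon*z_i(0,0)\|_{L^2(\Omega)}\lesssim2^{i(1-\delta)},\qquad \|P\rho_\epsilon*G_i\|_{L^1}\lesssim2^{i(1-\delta-\frac{d+2}2)} .
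\]
For fixed $i$, the three objects are continuous in $\epsilon\in[0,1]$ in these norms.
\end{lemma}

\begin{proof}
Let $m(k)$ be homogeneous of degree $l>0$ and smooth away from $0$, and let $r\le1$. A dyadic decomposition in $k$ shows that the multiplier $\hat\rho(\epsilon k)m(k)e^{-4\pi^2r|k|^2}$ has a kernel bounded by $C(\sqrt r+|x|)^{-d-l}$, uniformly in $\epsilon$. The bound survives periodization. Therefore
\[
|P\rho_\epsilon*K_i(t,x)|\lesssim2^{i(d+1)}(1+2^i|x|)^{-d-1}\mathbf 1_{0\le t\le4^{-i}},
\]
and the first estimate follows because $\gamma<1$. The same bound, or the usual heat kernel bound if $\fa=0$, gives $\|P\rho_\epsilon*G_i\|_{L^1}\lesssim2^{i(\fa-2)}$. Here $\fa-2=s-\frac{d+2}2$ and $s<1-\delta$. By the It\^o isometry, the square of the second quantity is at most $C4^{-i}\sum_{k\ne0}|k|^{2\fa}e^{-c4^{-i}|k|^2}\lesssim2^{2is}$. Continuity follows by dominated convergence.
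\end{proof}

\subsection{Anti-divergence operators}
The operator $\cR f=(\nabla+\nabla^T)\Delta^{-1}f-(\Delta^{-1}\Div f)\Id$ takes values in symmetric matrices and satisfies $\Div\cR f=f-\int f$. Its kernel is integrable, so it is bounded on $L^1$. If $f$ has mean zero and is $\sigma^{-1}\mathbb Z^d$-periodic with $\sigma\in\N$, scaling gives $\|\cR f\|_{L^1}\lesssim\sigma^{-1}\|f\|_{L^1}$. For such $f$ and a scalar $a$ we put $\mathcal B(a,f)=a\cR f-\cR((\cR f)\nabla a)$, as in \cite{CL22}. Then
\begin{equation}\label{bil}
\PP\Div\mathcal B(a,f)=\PP(af),\qquad \|\mathcal B(a,f)\|_{L^1}\lesssim\sigma^{-1}\|a\|_{C^1}\|f\|_{L^1}.
\end{equation}

\section{Analytic decomposition and estimates for stochastic objects}\label{sec:sto}

In this section the constants may depend on the mollifier and on the tree under consideration. Only finitely many trees will be used.

\subsection{Trees}
We consider finite rooted planar binary trees $\tau$. Each leaf is a \emph{noise}, an \emph{input} or a \emph{direction}, and there is at most one direction. Directions serve only to describe Malliavin derivatives. Let $m(\tau)$ be the number of inputs, $m_*(\tau)\in\{0,1\}$ the number of directions, and $n(\tau)$ the number of leaves that are not inputs. Define
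\[
\deg\tau=2-m(\tau)-n(\tau)\delta-\tfrac{d+2}2\,m_*(\tau).
\]
An \emph{edge} is a vertex $e$ which is neither the root nor an input; we think of it as the link to its parent. We write $\tau_e$ for the subtree rooted at $e$. A \emph{decoration} assigns to every edge a set $I_e\subset\N_0$ and a number $\epsilon_e\in[0,1]$. With the product topology, decorations form a compact metrizable space. The \emph{finite} decorations, in which all $I_e$ are finite, are dense in it.

Let $\tau$ have at least two leaves and a finite decoration. Attach a vector valued function $f_a$ to the $a$-th input and a vector valued function $h$ to the direction. Define recursively
\[
F^\tau=U^{e_1}\otimes U^{e_2},
\]
where $e_1,e_2$ are the children of the root. If $e$ is the $a$-th input, then $U^e=f_a$. Otherwise $U^e=\sum_{i\in I_e}U^e_i$, where
\[
U_i^e=\rho_{\epsilon_e}*z_i,\qquad U_i^e=\rho_{\epsilon_e}*G_ih,\qquad\text{or}\qquad U_i^e=\rho_{\epsilon_e}*K_iF^{\tau_e},
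\]
according as $e$ is a noise, a direction, or an inner vertex. Thus $F^\tau$ is a random multilinear operator. We write $F_j^\tau$ for the operator obtained when every $I_e$ is replaced by $I_e\cap[j,\infty)$.

A \emph{cut} is a set $C$ of edges, none of which lies in the subtree of another. Let $\tau/C$ be the tree in which every $\tau_e$ with $e\in C$ is replaced by an input. Then
\begin{equation}\label{add}
\deg\tau=\deg(\tau/C)+\sum_{e\in C}(\deg\tau_e-1).
\end{equation}
Starting from the root, split each $U^e$ into its parts with $i\ge j$ and with $i<j$, and stop along a branch as soon as the second part is chosen. This gives
\begin{equation}\label{cut}
F^\tau=\sum_CF_j^{\tau/C}\big((U^e_{<j})_{e\in C}\big),\qquad U^e_{<j}:=\sum_{i\in I_e,\ i<j}U^e_i .
\end{equation}
The sum includes the empty cut, and the original inputs are not displayed.

Let $T$ be a random multilinear operator of the kind just described. Let $k$ be the kernel defined by
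\[
S_jT(S_jf_1,\dots,S_jf_m,h)(y)=\int k(y;y_1,\dots,y_m,y_*)f_1(y_1)\cdots f_m(y_m)h(y_*)\,\dif y_1\cdots\dif y_m\dif y_* .
\]
The variable $y_*$ is absent if there is no direction. The values of $k$ lie in a finite sum of Wiener chaoses, and their laws are invariant under a simultaneous translation of all arguments. We set
\[
\|T\|_j=\int\|k(0;y_1,\dots,y_m,y_*)\|_{L^2(\Omega)}\max_{a\le m}w_j(y_a)\,\dif y_1\cdots\dif y_m\dif y_*,
\]
with weight $1$ if $m=0$. If $m=m_*=0$, we identify $T$ with its centered version and set $\|T\|_j=\|S_jT(0)-\E S_jT(0)\|_{L^2(\Omega)}$. This does not affect the recursion, since $K_i$ annihilates constants. For a vector valued operator $U$ we define $[U]_j$ in the same way, but with $P_j$ in place of $S_j$ on the output, and without centering.

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item If $j\le i$, then $\|T\|_j\lesssim\|T\|_i$. If $U$ has no inputs, then also $[U]_i\lesssim[U]_j$.
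\item Substituting $U_1,\dots,U_l$ for some inputs of $T$ gives an operator of norm $\|\cdot\|_j$ at most $C\|T\|_j\prod_a[U_a]_j$.
\item $[\rho_\epsilon*K_jT]_j\lesssim2^{-j}\|T\|_j$.
\item Let $T$ have one input, no direction and $n$ noises. Let $q\ge2$, $\frac1r=\frac1{r'}+\frac1q\le1$ and $\frac1p=\frac1{p'}+\frac1q\le1$. Then every field $\phi$ satisfies
\[
\|S_jT\phi\|_{r,p}\lesssim q^{n/2}\|T\|_j\|P_j\phi\|_{r',p'} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{pi}, from $w_j\le w_i$, and from $w_j(y+y')\le w_j(y)w_j(y')$. For (2), write $U_a=S_jP_jU_a$ and compose the kernels. Then use H\"older's inequality in $\omega$, hypercontractivity, translation invariance and the submultiplicativity of $w_j$. For (3), write $P_jK_jT=(P_j^2K_j)S_jT$ and use Lemma \ref{lem:ker}. For (4), write
\[
S_jT\phi(0,x)=\int k\big((0,x);(0,x)+y\big)\,P_j\phi\big((0,x)+y\big)\,\dif y .
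\]
Apply Minkowski's inequality in $y$, and H\"older's inequality in $x$ and in $\omega$. By translation invariance, the $L^q(\Omega\times\T^d)$-norm of the first factor equals $\|k(0;y)\|_{L^q(\Omega)}$, and \eqref{gauss} applies. No independence between $T$ and $\phi$ is needed.
\end{proof}

\subsection{Estimates for trees}

\begin{proposition}\label{prop:tree}
For every tree $\tau$ with at least two leaves,
\[
\|F_j^\tau\|_j\lesssim2^{j\deg\tau},
\]
uniformly in $j$ and in the finite decoration. For fixed $j$, $F_j^\tau$ extends to a function of arbitrary decorations that is continuous in the norm $\|\cdot\|_j$.
\end{proposition}

\begin{proof}
We argue by induction on the number of edges. A tree without edges is the product of two inputs. It has degree $0$, and the bound follows from \eqref{Sj}. Now let $\tau$ have at least one edge. For a finite decoration,
\[
F_j^\tau=\sum_{i\ge j}D_i^\tau,\qquad D_i^\tau:=F_i^\tau-F^\tau_{i+1}.
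\]

\emph{Step 1: one scale.} Apply \eqref{cut} at level $i+1$ to $F_i^\tau$. This expresses $D_i^\tau$ as a sum over non-empty cuts $C$ of the operators $F_{i+1}^{\tau/C}$, evaluated at
\[
\mathbf 1_{i\in I_e}\,\rho_{\epsilon_e}*z_i,\qquad \mathbf 1_{i\in I_e}\,\rho_{\epsilon_e}*G_ih\qquad\text{or}\qquad\mathbf 1_{i\in I_e}\,\rho_{\epsilon_e}*K_iF_i^{\tau_e},\qquad e\in C .
\]
The trees $\tau/C$ and $\tau_e$ have fewer edges than $\tau$. By the induction hypothesis and Lemmas \ref{lem:ker} and \ref{lem:rules}, each displayed argument has norm $[\,\cdot\,]_i\lesssim2^{i(\deg\tau_e-1)}$. Also $\|F_{i+1}^{\tau/C}\|_i\lesssim2^{i\deg(\tau/C)}$. Hence \eqref{add} gives
\begin{equation}\label{Di}
\|D_i^\tau\|_i\lesssim2^{i\deg\tau}.
\end{equation}
This bound holds for all trees with the given number of edges. If $m(\tau)\ge2$ or $m_*(\tau)=1$, then $\deg\tau<0$. In that case we sum over $i\ge j$, using Lemma \ref{lem:rules}(1).

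It remains to treat $m_*=0$ and $m\in\{0,1\}$. Then $\deg\tau\le2-2\delta$ if $m=0$, and $\deg\tau\le1-\delta<\gamma$ if $m=1$. It therefore suffices to prove that, for $i\ge j$,
\begin{equation}\label{gain}
\|D_i^\tau\|_j\lesssim4^{j-i}\,2^{i\deg\tau}\quad(m=0),\qquad\qquad \|D_i^\tau\|_j\lesssim2^{\gamma(j-i)}2^{i\deg\tau}\quad(m=1).
\end{equation}

\emph{Step 2: fluctuations.} If $m=0$, let $X=S_iD_i^\tau$. If $m=1$, let $k$ be the kernel of $S_iD_i^\tau S_i$ and let $X(y)=\int k(y;y_1)\dif y_1$. In this case $X$ is the response to a constant input. We claim that every deterministic $\psi\in L^1\cap L^2$ satisfies
\begin{equation}\label{clt}
\Big\|\int\psi\,(X-\E X)\,\dif y\Big\|_{L^2(\Omega)}\lesssim2^{i(\deg\tau-\frac{d+2}2)}\|\psi\|_{L^2}.
\end{equation}
The Malliavin derivative of $z_l$ in the direction $h$ is $G_lh$. By the Leibniz rule, the derivative of $D_i^\tau$ is the sum of the $D_i^{\tau'}$, where $\tau'$ is obtained by turning one noise into a direction. These trees have as many edges as $\tau$, and $\deg\tau'=\deg\tau-\frac{d+2}2$. By \eqref{Di} for $\tau'$, we have $D_hX(y)=\int k'(y;y_*)h(y_*)\dif y_*$, where
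\[
\|k'(y;y_*)\|_{L^2(\Omega)}=\bar k(y_*-y),\qquad\|\bar k\|_{L^1}\lesssim2^{i\deg\tau'} .
\]
By the inequalities of Poincar\'e, Minkowski and Young, the left hand side of \eqref{clt} is at most $\||\psi|*\bar k\|_{L^2}\le\|\psi\|_{L^2}\|\bar k\|_{L^1}$. This proves the claim.

\emph{Step 3: no input.} By \eqref{pi}, $S_jD_i^\tau=(1-\vartheta)^4S_jX+\pi'*X$ with $\vartheta=4^{j-i}$. The second term contributes $O(\vartheta2^{i\deg\tau})$ by \eqref{Di}. For the first term we use \eqref{clt} and $\|S_j\|_{L^2}\lesssim2^{j(d+2)/2}$. Since $\frac{d+2}2\ge2$, the first bound in \eqref{gain} follows.

\emph{Step 4: one input.} We first show that $\E X=0$. Write $f^-(t,x)=-f(t,-x)$. The map $B\mapsto B^-$ preserves the law of $B$. The kernels $G_l$, $S_i$ and $\rho_\epsilon$ are even in $x$, and $K_l$ is odd. Hence replacing $(B,f)$ by $(B^-,f^-)$ turns $S_iD_i^\tau(f)(t,x)$ into $S_iD_i^\tau(f)(t,-x)$. For constant $f$ we have $f^-=-f$, and $\E X$ does not depend on $y$. Thus $\E X=-\E X$.

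Now apply \eqref{pi} to both the input and the output. Up to an error $O(\vartheta2^{i\deg\tau})$, it suffices to estimate the kernel
\begin{align*}
\iint S_j(-y)k(y;y_1)S_j(y_1-y')\,\dif y_1\dif y&=\int S_j(-y)S_j(y-y')X(y)\,\dif y\\
&\quad+\iint S_j(-y)k(y;y_1)\big[S_j(y_1-y')-S_j(y-y')\big]\dif y_1\dif y
\end{align*}
in $L^1(w_j(y')\dif y';L^2(\Omega))$. By \eqref{Sj},
\[
\int\|S_j(-\,\cdot)S_j(\cdot-y')\|_{L^2}\,w_j(y')\,\dif y'\lesssim2^{j(d+2)/2}.
\]
So by \eqref{clt} the first term contributes $O(\vartheta2^{i\deg\tau})$. Again by \eqref{Sj}, distinguishing whether or not $2^j|y_1-y|\le1$,
\[
\int|S_j(y_1-y')-S_j(y-y')|\,w_j(y')\,\dif y'\lesssim w_j(y)(2^j|y_1-y|)^\gamma\le2^{\gamma(j-i)}w_j(y)w_i(y_1-y).
\]
So the second term contributes $O(2^{\gamma(j-i)}\|D_i^\tau\|_i)$. This proves \eqref{gain}.

\emph{Step 5: continuity.} By the formula in Step 1, the induction hypothesis and Lemma \ref{lem:ker}, each $D_i^\tau$ extends continuously to all decorations. The series $\sum_{i\ge j}D_i^\tau$ converges in $\|\cdot\|_j$ uniformly in the decoration. Its sum is the required extension.
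\end{proof}

\begin{corollary}\label{cor:tree}
Let $\tau$ have no direction. Suppose that, whenever $I_e\not\subset[j,\infty)$, the subtree $\tau_e$ has no input and at most $N$ leaves. Then $\|F^\tau\|_j\lesssim2^{j\deg\tau}$ uniformly in $j$, and $F^\tau$ is continuous in $\|\cdot\|_j$ among such decorations.
\end{corollary}

\begin{proof}
We use induction on the number of edges, for all $j$ at once. In \eqref{cut} only those cuts contribute for which every $\tau_e$, $e\in C$, has no input and at most $N$ leaves. Such a subtree is either a single noise or satisfies the hypothesis at every level $i$. Since $n(\tau_e)\delta\le N\delta<1$, Lemmas \ref{lem:ker} and \ref{lem:rules} give
\[
[U^e_{<j}]_j\lesssim\sum_{i<j}2^{i(1-n(\tau_e)\delta)}\lesssim2^{j(\deg\tau_e-1)}.
\]
We conclude by Proposition \ref{prop:tree}, Lemma \ref{lem:rules}(2) and \eqref{add}. Continuity follows from the same finite formula.
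\end{proof}

\subsection{The equation for $v$}
We introduce a cutoff $M\in\N\cup\{\infty\}$, meaning that $z_i$ and $K_i$ are replaced by $0$ for $i\ge M$. We usually omit it from the notation, and $M=\infty$ unless stated otherwise. For finite $M$ define
\[
Z^1=\sum_{i\geq0}z_i,\qquad Z^n=K_{\ge0}\,\Xi^{n,0}\quad(2\le n\le N),\qquad \Xi^{n,\epsilon}=\sum_{k+l=n,\ k,l\le N}Z^k_\epsilon\otimes Z^l_\epsilon .
\]
This is \eqref{defZ} with a cutoff. We split
\[
Z_\epsilon\otimes Z_\epsilon=\Xi^\epsilon+\Psi^\epsilon,\qquad \Xi^\epsilon:=\sum_{2\le n\le N}\Xi^{n,\epsilon},\qquad\Psi^\epsilon:=\sum_{N<n\le2N}\Xi^{n,\epsilon}.
\]

\begin{proposition}\label{prop:Z}
As $M\to\infty$, each $Z^n$ converges in $L^2(\Omega;C([0,1];H^{-1}))$ to a stationary adapted process. For $M=\infty$, $\Xi^\epsilon$ converges in $\LL^-$ as $\epsilon\to0$ to a limit $\Xi$ which does not depend on the mollifier. There is a stress $R^Z\in\LL^1$ such that
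\begin{equation}\label{eqZ}
\cL Z+\PP\Div\Xi=\zeta+\PP\Div R^Z .
\end{equation}
\end{proposition}

\begin{proof}
Each $\Xi^{n,\epsilon}$ is a finite sum of decorated trees that satisfy the hypothesis of Corollary \ref{cor:tree} at every level. So $\|\Xi^{n,\epsilon}\|_i\lesssim2^{i(2-n\delta)}$, with joint continuity in $(M,\epsilon)\in(\N\cup\{\infty\})\times[0,1]$.

The operator $K_i$ is $\PP\Div$ composed with a time-localized heat kernel. This kernel, even after $P_i^2$ is applied to it, has $L^1$-norm $O(4^{-i})$. Together with hypercontractivity this gives, for all $r<\infty$,
\[
\|P_iK_i\Xi^{n,0}(0)\|_{L^r(\Omega;H^{-1})}\lesssim2^{-in\delta}.
\]
The It\^o isometry gives $\|P_iz_i(0)\|_{L^r(\Omega;H^{-1})}\lesssim(1+i)^{1/2}2^{i(s-1)}\lesssim2^{-i\delta}$. Now \eqref{emb} with $2/r<\delta$ and dominated convergence prove the first assertion.

In particular, for $\epsilon>0$ the fields $Z_\epsilon^n$ converge in $\LL^2$ as $M\to\infty$. Hence for $M=\infty$ the tree expression $\Xi^{n,\epsilon}$ agrees, modulo constants, with the sum of pointwise products. The second assertion is then the continuity at $\epsilon=0$.

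For finite $M$, \eqref{LK} gives $\cL Z=(Q_M-Q_0)(\zeta-\PP\Div\Xi^0)$. Letting $M\to\infty$, we obtain \eqref{eqZ} with $R^Z=Q_0\Xi-\cR Q_0\zeta$.
\end{proof}

In view of \eqref{eqZ}, we look for $v$ among the solutions of the following relaxed problem.

\begin{definition}\label{def:rel}
A pair $(v,R)$, consisting of $v\in\cX\cap\LL^2$ and a stress $R\in\LL^1$, is a \emph{relaxed solution} if there is $\Pi(v)\in\LL^-$ such that $\Psi^\epsilon+2Z_\epsilon\odot v_\epsilon\to\Pi(v)$ in $\LL^-$ for every mollifier, and, in the sense of distributions,
\begin{equation}\label{rel}
\cL v+\PP\Div\big(\Pi(v)+v\otimes v+R^Z\big)=\PP\Div R .
\end{equation}
\end{definition}

If $(v,0)$ is a relaxed solution, then $u=Z+v$ is a solution in the sense of Definition \ref{def:sol}. Indeed, $W^{\beta,6/5}\subset H^{-1}$, and $u_\epsilon\otimes u_\epsilon\to\Xi+\Pi(v)+v\otimes v$ in $\LL^-$. It remains to add \eqref{eqZ} and \eqref{rel}.

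\section{Analytic construction}\label{sec:con}

Each step of the iteration adds a regular perturbation, which cancels the stress, and an irregular one, which compensates for the interaction of the regular one with $Z$. The following quantity measures that interaction. Let $\frac1{p_1}=1-\kappa$ and $\frac1{p_2}=\frac12-\kappa$. For a regular field $f$ and $J\in\N_0$ put
\[
\cA_J(f):=2^{J(1-\delta+\kappa)}\|P_Jf\|_{1/\kappa,\,p_1}+2^{-3\kappa J}\|P_Jf\|_{1/\kappa,\,p_2}.
\]
The regular perturbation is provided by the next proposition, proved in Section \ref{sec:it}.

\begin{proposition}\label{prop:it}
Let $v\in\LL^2$, let $R\in\LL^1$ be a stress, and let $\eta\in(0,1)$. There are regular velocity fields $f_1,f_2$, integers $J_1,J_2$ and a stress $R^2\in\LL^1$ such that $w=f_1+f_2$ satisfies
\begin{gather}
\cL w+\PP\Div(w\otimes w+R)=\PP\Div R^2,\label{it1}\\
\|w\|_2^2\le C_0(\|R\|_1+\eta),\label{it2}\\
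\|R^2\|_1+\|v\otimes w\|_1+\|w\|_\cX+\cA_{J_1}(f_1)+\cA_{J_2}(f_2)\le\eta .\label{it3}
\end{gather}
The constant $C_0$ depends only on $d$.
\end{proposition}

The irregular perturbation is provided by the following proposition, proved in Section \ref{sec:v1}.

\begin{proposition}\label{prop:v1}
Let $f$ be a regular velocity field, $J\in\N_0$ and $c\in\{0,1\}$. There are a velocity field $v^1\in\cX\cap\LL^2$, a stress $R^1\in\LL^1$ and $\Pi\in\LL^-$ such that, for every mollifier,
\begin{gather}
\cL v^1+\PP\Div\Pi=\PP\Div R^1,\qquad \lim_{\epsilon\to0}\big(c\Psi^\epsilon+2Z_\epsilon\odot(f+v^1)_\epsilon\big)=\Pi\quad\text{in }\LL^-,\label{v1a}\\
\nn{v^1}_2\lesssim2^{-3\kappa J}\big(\|P_Jf\|_{1/\kappa,\,p_2}+c\big).\label{v1b}
\end{gather}
If $c=0$, then moreover
\begin{equation}\label{v1c}
\|R^1\|_1\lesssim\cA_J(f),\qquad \sup_{\epsilon\in(0,1]}\|Z_\epsilon\odot(f+v^1)_\epsilon\|_-\le C_\rho\,\cA_J(f).
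\end{equation}
The constants do not depend on $f$ or $J$, and only $C_\rho$ depends on the mollifier.
\end{proposition}

The two propositions yield the following result.

\begin{theorem}\label{thm:con}
For every $U\in\cX$ and $\aleph\in(0,1)$ there is a relaxed solution $(v,0)$ with $\|v-U\|_\cX\le\aleph$.
\end{theorem}

\begin{proof}
By density we may assume that $U$ is regular. It also suffices to obtain $\|v-U\|_\cX\lesssim\aleph$.

Apply Proposition \ref{prop:v1} with $f=U$ and $c=1$. Since $P_JU$ stays bounded as $J\to\infty$, \eqref{v1b} allows us to choose $J$ with $\nn{v^1}_2\le\aleph$. Then
\[
v_0=U+v^1,\qquad R_0=R^1+R^Z+v_0\otimes v_0+\cR\cL U
\]
is a relaxed solution.

Given a relaxed solution $(v_q,R_q)$, apply Proposition \ref{prop:it} to $v_q$ and $R_q$ with a number $\eta_q\le4^{-q}\aleph$, to be chosen below. Then apply Proposition \ref{prop:v1} with $c=0$ to $(f_1,J_1)$ and to $(f_2,J_2)$. Let $v^1$, $R^1$ and $\Pi$ now denote the sums of the two outputs. By \eqref{it3}--\eqref{v1c} we have $\nn{v^1}_2+\|R^1\|_1\lesssim\eta_q$. Put
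\begin{align*}
v_{q+1}&=v_q+w+v^1,\\
R_{q+1}&=R^1+R^2+2v_q\odot w+2(v_q+w)\odot v^1+v^1\otimes v^1 .
\end{align*}
Adding \eqref{rel}, \eqref{it1} and \eqref{v1a} shows that $(v_{q+1},R_{q+1})$ is a relaxed solution, with $\Pi(v_{q+1})=\Pi(v_q)+\Pi$. Moreover,
\[
\|R_{q+1}\|_1\lesssim\eta_q\big(1+\|v_q\|_2+\|R_q\|_1^{1/2}\big).
\]
We choose $\eta_q$ so small that $\|R_{q+1}\|_1\le4^{-q}$. We also have
\begin{gather*}
\|v_{q+1}-v_q\|_2\lesssim\|R_q\|_1^{1/2}+\eta_q^{1/2},\qquad \|v_{q+1}-v_q\|_\cX\lesssim\eta_q,\\
\sup_{\epsilon\in(0,1]}\|Z_\epsilon\odot(v_{q+1}-v_q)_\epsilon\|_-\le C_\rho\eta_q .
\end{gather*}
Thus $v_q$ converges in $\LL^2\cap\cX$ to some $v$ with $\|v-U\|_\cX\lesssim\aleph$.

For each mollifier, $Z_\epsilon\odot(v_q)_\epsilon\to Z_\epsilon\odot v_\epsilon$ in $\LL^-$ as $q\to\infty$, uniformly in $\epsilon$. We may therefore exchange the limits in $q$ and $\epsilon$. It follows that $\Pi(v)=\lim_q\Pi(v_q)$ exists and does not depend on the mollifier. Passing to the limit in \eqref{rel} completes the proof.
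\end{proof}

\section{Estimate of $v^1$ -- proof of Proposition \ref{prop:v1}}\label{sec:v1}

We perform the construction with a finite cutoff $M>J$, prove bounds that are uniform in $M$, and then let $M\to\infty$. Put $N'=2N+2$, so that $N'\delta>2$.

\subsection{Definition of $v^1$}
For $1\le n\le N$ let $V^n\phi=2Z^n\odot\phi$. For $j\ge0$ and $n\geq1$ define
\begin{align*}
V_j^n&=\sum_{r\ge1}\ \sum_{n_1+\dots+n_r=n}V^{n_1}K_{\ge j}V^{n_2}\cdots K_{\ge j}V^{n_r},\\
\Psi_j^n&=\sum_{r\ge0}\ \sum_{N<l\le2N}\ \sum_{n_1+\dots+n_r=n-l}V^{n_1}K_{\ge j}\cdots V^{n_r}K_{\ge j}\,\Xi^{l,0},
\end{align*}
where $1\le n_a\le N$. Note that $\Psi_j^n=0$ for $n\le N$. An additional superscript $\epsilon$ means that both factors of the outermost product are mollified at scale $\epsilon$. Put
\[
\cN_j^{n,\epsilon}(\phi)=c\Psi_j^{n,\epsilon}+V_j^{n,\epsilon}\phi,\qquad \cN_j^\epsilon=\sum_{n\le N'}\cN_j^{n,\epsilon},
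\]
and omit $\epsilon$ when it equals $0$. All these expressions are symmetric matrices. Writing $K_{\ge j}=K_{\ge j+1}+K_j$ and sorting the terms by the leftmost occurrence of $K_j$, we find
\begin{equation}\label{res}
\cN_j^{n,\epsilon}(\phi)=\cN_{j+1}^{n,\epsilon}(\phi)+\sum_{k+l=n}V_{j+1}^{k,\epsilon}K_j\cN_j^l(\phi).
\end{equation}

We define
\begin{equation}\label{rec}
\phi_J=f,\qquad\phi_{j+1}=\phi_j+K_j\cN_j(\phi_j),\qquad v^1=\sum_{j\ge J}K_j\cN_j(\phi_j).
\end{equation}
All the operators involved are causal and commute with the shifts. Hence $v^1$ is a velocity field. By \eqref{res}, the terms of order at most $N'$ cancel in the difference
\begin{equation}\label{Ej}
\cN_{j+1}^\epsilon(\phi_{j+1})-\cN_j^\epsilon(\phi_j)=\sum_{k,l\le N',\ k+l>N'}V_{j+1}^{k,\epsilon}K_j\cN_j^l(\phi_j)=:E_j^\epsilon .
\end{equation}
Since $K_{\ge M}=0$, we have $\phi_M=f+v^1$ and $\cN_M^\epsilon(\phi_M)=c\Psi^\epsilon+2Z_\epsilon\odot(\phi_M)_\epsilon$. Summing \eqref{Ej} therefore gives
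\begin{equation}\label{prod}
c\Psi^\epsilon+2Z_\epsilon\odot(f+v^1)_\epsilon=\cN_J^\epsilon(f)+\sum_{j\ge J}E_j^\epsilon=:\Pi^\epsilon .
\end{equation}
By \eqref{LK}, $\cL v^1=-\PP\Div\sum_{J\le j<M}(Q_{j+1}-Q_j)\cN_j(\phi_j)$. Summation by parts yields
\begin{equation}\label{eqv1}
\cL v^1+\PP\Div Q_M\Pi^0=\PP\Div R^1,\qquad R^1:=Q_J\cN_J(f)+\sum_{j\ge J}Q_{j+1}E_j^0 .
\end{equation}
From now on every $\Psi_j^{n,\epsilon}$ is replaced by its centered version. This does not change $\phi_j$ or $E_j^\epsilon$. It changes $\Pi^\epsilon$ and $R^1$ only by deterministic constants.

\subsection{Proof of \eqref{v1b}}
The expressions $V_j^{n,\epsilon}$ and $\Psi_j^{n,\epsilon}$ are finite sums of decorated trees with $n$ noises, and with one input and no input respectively. If the input is a child of the root, we apply the tree to $\phi_\epsilon$ instead of $\phi$. The edges coming from a factor $K_{\ge j}$ have $I_e=[j,M)$. Every other edge belongs to some $Z^k$ with $k\le N$. So Corollary \ref{cor:tree} applies. With exponents as in Lemma \ref{lem:rules}(4), and $r,p$ in a bounded range, we obtain
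\begin{equation}\label{Vb}
\|S_jV_j^{n,\epsilon}\phi\|_{r,p}\lesssim q^{n/2}2^{j(1-n\delta)}\|P_j\phi\|_{r',p'},\qquad \|S_j\Psi_j^{n,\epsilon}\|_{r,p}\lesssim2^{j(2-n\delta)}.
\end{equation}

Each application of $V_j^n$ costs some integrability, and we make these costs summable. Let $q_j=8(j+1)^2/\kappa$ and $\iota_j=\sum_{i<j}q_i^{-1}$, so that $\iota_j<\kappa/4$. Fix $p\in\{p_1,p_2\}$. Let $\|\cdot\|_{(j)}$ be the norm $\|\cdot\|_{\tilde r,\tilde p}$ with
\[
1/\tilde r=\kappa+\iota_j,\qquad 1/\tilde p=1/p+\iota_j .
\]
These norms decrease with $j$. Put $x_j=\|P_j\phi_j\|_{(j)}$. By \eqref{Vb} with $q=q_j$, by Lemma \ref{lem:ker}, and since $q_j^{N'}\lesssim2^{\kappa j}$,
\begin{equation}\label{inc}
\|P_jK_j\cN_j(\phi_j)\|_{(j+1)}\lesssim2^{j(\kappa-\delta)}x_j+c2^{-j\beta_0}.
\end{equation}
Now $P_{j+1}=\pi_{j,j+1}*P_j$, and $\pi_{j,j+1}$ is a probability measure. Therefore
\[
x_{j+1}\le\big(1+C2^{j(\kappa-\delta)}\big)x_j+Cc2^{-j\beta_0},
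\]
and consequently
\begin{equation}\label{xj}
\sup_{j\ge J}x_j\lesssim\|P_Jf\|_{1/\kappa,\,p}+c .
\end{equation}
Take $p=p_2$. Then $\|\cdot\|_{(j+1)}$ dominates $\|\cdot\|_{1/(2\kappa),\,2}$. Using \eqref{emb}, \eqref{inc}, \eqref{xj} and $\beta_0<\delta$, we get
\[
\nn{K_j\cN_j(\phi_j)}_2\lesssim2^{j(\beta+5\kappa-\beta_0)}\big(\|P_Jf\|_{1/\kappa,\,p_2}+c\big).
\]
By \eqref{par} the exponent is at most $-3\kappa j$. Summing over $j\ge J$ proves \eqref{v1b}, and also the continuity of the paths.

\subsection{Proof of \eqref{v1a} and \eqref{v1c}}
Take $p=p_1$. In \eqref{Ej} we apply \eqref{Vb} twice with $q=q_j$, and we use Lemma \ref{lem:ker} for the factor $K_j$ in between. The total loss in the reciprocal exponents is less than $\kappa$, so all exponents remain at least $1$. Since $(k+l)\delta>2+\delta$,
\begin{equation}\label{Eb}
\|S_jE_j^\epsilon\|_1\lesssim q_j^{N'}2^{j(2-(N'+1)\delta)}(x_j+c)\lesssim2^{j(\kappa-\delta)}\big(\|P_Jf\|_{1/\kappa,\,p_1}+c\big).
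\end{equation}
Similarly,
\begin{equation}\label{Nb}
\|S_J\cN_J^\epsilon(f)\|_1\lesssim2^{J(1-\delta+\kappa)}\|P_Jf\|_{1/\kappa,\,p_1}+c2^J .
\end{equation}
The kernels $Q_JP_J$, $Q_{j+1}P_j$ and $S_0P_j$ have bounded total variation. So \eqref{Eb} and \eqref{Nb} bound both $\|R^1\|_1$ and $\|\Pi^\epsilon\|_-$. For $c=0$ this gives \eqref{v1c}, uniformly in $M$.

It remains to pass to the limit. By Corollary \ref{cor:tree} and induction on $j$, each term of the series in \eqref{rec}, \eqref{prod} and \eqref{eqv1} is continuous in $(M,\epsilon)$, including at $M=\infty$ and $\epsilon=0$, in the norm in which it was estimated. The series converge uniformly. Hence $v^1$, $R^1$ and $\Pi^\epsilon$ converge as $M\to\infty$, and $\Pi^\epsilon$ is jointly continuous in $(M,\epsilon)$ with values in $\LL^-$.

For fixed $\epsilon>0$, the left hand side of \eqref{prod} converges in $\LL^1$, because $Z_\epsilon^n$ and $v^1$ converge in $\LL^2$. So \eqref{prod} holds in $\LL^-$ for $M=\infty$. Let $\Pi$ be the value of $\Pi^\epsilon$ at $M=\infty$ and $\epsilon=0$. It does not involve the mollifier, and neither do $v^1$ and $R^1$. Finally, $Q_M\to\Id$ strongly on $\LL^-$, so \eqref{eqv1} passes to the limit. This proves \eqref{v1a}. \qed

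\section{Detailed iteration -- proof of Proposition \ref{prop:it}}\label{sec:it}

\subsection{Choice of parameters}
We first fix a smooth approximation of $R$, which determines amplitudes $a_\xi$. The remaining parameters are then chosen in the following order, each depending on the earlier ones:
\[
A\text{ and }\sigma\in\N\text{ large},\qquad\varepsilon\text{ small},\qquad J_1\text{ large},\qquad J_2\text{ large}.
\]
We write $C_a$ for constants that depend only on the amplitudes. We write $o(1)$ for quantities that tend to $0$ as $J_2\to\infty$ with everything else fixed.

Both $f_1$ and $f_2$ will satisfy a bound of the form
\begin{equation}\label{crit}
\|P_Jf\|_{r,p}\le C_{r,p}\,2^{J(1-2/p)}\qquad\text{for all }r,p\in(1,\infty),
\end{equation}
with constants independent of $J$. By the definition of $\cA_J$, and by \eqref{emb} with $r=1/\kappa$, this implies
\begin{equation}\label{small}
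\cA_J(f)+\|f\|_\cX\lesssim2^{J(3\kappa-\delta)}+2^{-\kappa J}+2^{J(\beta+2\kappa-\frac23)}\longrightarrow0\qquad(J\to\infty).
\end{equation}

\subsection{Mollification}
Replace $R$ by $R\mathbf 1_{|R|\le L}$, and convolve with a smooth space-time approximation of the identity supported in $\{\ell\le t\le2\ell\}$. For large $L$ and small $\ell>0$ we obtain a stress $\bar R$ with $\|R-\bar R\|_1\le\eta/2$. All derivatives of $\bar R$ are bounded by deterministic constants, and $\bar R(t)$ is $\cF_{t-\ell}$-measurable.

Let $\Lambda$ consist of the vectors $e_k$ and $(e_k\pm e_l)/\sqrt2$, $k<l$. The matrices $\xi\otimes\xi$, $\xi\in\Lambda$, span the symmetric matrices, and their sum is $d\,\Id$. Choose linear forms $L_\xi$ such that $Y=\sum_\xi L_\xi(Y)\xi\otimes\xi$ for every symmetric $Y$. Put $\varrho=C_d(\eta^2+|\bar R|^2)^{1/2}$, with $C_d$ so large that $\varrho\ge2|L_\xi(\bar R)|$. Define $a_\xi=(\varrho-L_\xi(\bar R))^{1/2}$. Then
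\begin{equation}\label{amp}
\sum_\xi a_\xi^2\,\xi\otimes\xi=d\varrho\,\Id-\bar R,\qquad\sum_\xi\|a_\xi\|_2^2\lesssim\|R\|_1+\eta .
\end{equation}
The $a_\xi$ also have deterministically bounded derivatives, and $a_\xi(t)$ is $\cF_{t-\ell}$-measurable.

\subsection{Construction of $w$}
Let $\Theta_\xi,g_\xi,h_\xi$ be the processes of Lemma \ref{lem:clock}, with parameters $\varepsilon$ and $\nu=4^{J_1}>1/\ell$. The first perturbation is the temporal corrector
\[
f_1=-\PP\sum_\xi h_\xi\Div(a_\xi^2\,\xi\otimes\xi).
\]

For each $\xi$ let $b,W,T$ be the profiles of Lemma \ref{lem:prof} with parameter $A$. We suppress their dependence on $\xi$. Put $\mu=2^{J_2}$ and $\lambda=\sigma\mu^{2/d}$, and note that $\lambda\le\sigma\mu$. For $F\in C_c^\infty(\R^d)$ define
\[
F^\lambda(t,x)=\sum_{k\in\sigma^{-1}\mathbb Z^d}F\big(\lambda(x-k-\mu\Theta_\xi(t)\xi)\big).
\]
For large $J_2$ the summands have disjoint supports. Then $(b^2)^\lambda=(b^\lambda)^2$, and
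\begin{equation}\label{jet}
\|F^\lambda(t)\|_{L^p(\T^d)}=\mu^{-2/p}\|F\|_{L^p(\R^d)},\qquad\partial_tF^\lambda=-\mu g_\xi\,\xi\cdot\nabla F^\lambda .
\end{equation}
In particular, $\mu^2(b^2)^\lambda$ is non-negative and $\sigma^{-1}\mathbb Z^d$-periodic, and it has mean one. The second perturbation is
\[
f_2=\PP\tilde f,\qquad\tilde f=\sum_\xi\mu g_\xi\big(a_\xi W^\lambda+a_\xi^2(b^2)^\lambda\xi\big).
\]
Its principal part is $w^{(p)}=\sum_\xi\mu g_\xi a_\xi b^\lambda\xi$. Both $f_1$ and $f_2$ are regular velocity fields.

\subsection{Verification of the estimates for $w$}
By Lemma \ref{lem:clock}(3), for all $r,p<\infty$,
\begin{equation}\label{f1}
\|f_1\|_{r,p}+\|P_{J_1}f_1\|_{r,p}\le C_{a,\varepsilon,r,p}\,2^{-J_1}.
\end{equation}
This implies \eqref{crit} for $f_1$. By \eqref{jet}, each space derivative of $\tilde f$ costs at most a factor $\lambda\le\sigma\mu$, and each time derivative at most a factor $\lambda\mu\le\sigma\mu^2$. The remaining factors are polynomials in $g_\xi$ and its derivatives. They have all moments and do not depend on $J_2$. Since $\PP$ is bounded on $L^p$, \eqref{crit} holds for $f_2$ with $J=J_2$. In particular $\|f_2\|_1=o(1)$.

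We turn to the $\LL^2$-norm. As $g_\xi g_{\xi'}=0$ for $\xi\ne\xi'$,
\begin{equation}\label{sq}
w^{(p)}\otimes w^{(p)}=\sum_\xi g_\xi^2a_\xi^2\,\mu^2(b^2)^\lambda\,\xi\otimes\xi .
\end{equation}
By periodicity we have, pathwise,
\[
\Big|\int a_\xi^2\mu^2(b^2)^\lambda\dif x-\int a_\xi^2\,\dif x\Big|\le C_a\sigma^{-1}.
\]
Moreover $g_\xi(0)$ is independent of $a_\xi(0)$, because $1/\nu<\ell$, and $\E g_\xi^2=1$. Hence
\begin{equation}\label{wp}
\|w^{(p)}\|_2^2\le\sum_\xi\|a_\xi\|_2^2+C_a\sigma^{-1}.
\end{equation}
Since $\Div W=0$,
\[
(\PP-\Id)(a_\xi W^\lambda)=-\nabla\Delta^{-1}(\nabla a_\xi\cdot W^\lambda)-\int a_\xi W^\lambda\dif x .
\]
By Sobolev embedding, its $L^2$-norm is at most $C_a\|W^\lambda\|_{L^{6/5}}=O(\mu^{-5/3})$. Together with \eqref{jet} and Lemma \ref{lem:prof}, this gives
\begin{equation}\label{wc}
\|f_2-w^{(p)}\|_2\le C_a\sum_\xi\big(\|W-b\xi\|_{L^2}+\|b^2\|_{L^2}\big)+o(1)\le C_aA^{-1/2}+o(1).
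\end{equation}
Now \eqref{it2} follows from \eqref{amp}, \eqref{f1}, \eqref{wp} and \eqref{wc}.

For any $\tilde v\in\LL^2$ and $L>0$ we have
\[
\|\tilde v\otimes f_2\|_1\le\|\tilde v\mathbf 1_{|\tilde v|>L}\|_2\|f_2\|_2+L\|f_2\|_1 .
\]
Since $f_2$ is bounded in $\LL^2$ and tends to $0$ in $\LL^1$, it follows that
\begin{equation}\label{cross}
\|v\otimes f_2\|_1+\|f_1\otimes f_2\|_1=o(1).
\end{equation}
Also $\|v\otimes f_1\|_1\le\|v\|_2\|f_1\|_2$. By \eqref{small} and \eqref{f1}, all terms in \eqref{it3} other than $\|R^2\|_1$ become arbitrarily small when $J_1$ and then $J_2$ are taken large.

\subsection{Definition of the Reynolds stress}
From $\partial_th_\xi=g_\xi^2-1-h_\xi$ we obtain
\begin{equation}\label{eqf1}
\cL f_1=\PP\Div\Big(\sum_\xi(1-g_\xi^2)a_\xi^2\,\xi\otimes\xi+R_{\rm tem}\Big),\qquad R_{\rm tem}:=\sum_\xi h_\xi\,(a_\xi^2-\cL a_\xi^2)\,\xi\otimes\xi .
\end{equation}
Next we use \eqref{jet}, \eqref{sq} and the identity $\xi\cdot\nabla W^\lambda=\Div T^\lambda$. The terms containing $\xi\cdot\nabla(b^2)^\lambda$ cancel, and we are left with
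\begin{align*}
\partial_t\tilde f+\Div(w^{(p)}\otimes w^{(p)})=\sum_\xi\Big[&g_\xi^2(\xi\cdot\nabla a_\xi^2)\,\mu^2(b^2)^\lambda\xi-\mu^2g_\xi^2a_\xi\Div T^\lambda\\
&+\mu\,\partial_t(g_\xi a_\xi)W^\lambda+\mu\,\partial_t(g_\xi a_\xi^2)(b^2)^\lambda\xi\Big].
\end{align*}
Note that $\Div(a_\xi^2\,\xi\otimes\xi)=(\xi\cdot\nabla a_\xi^2)\xi$ and $\Delta f_2=\PP\Div(\nabla\tilde f+\nabla^T\tilde f)$. Hence
\begin{equation}\label{eqf2}
\cL f_2+\PP\Div(f_2\otimes f_2)=\PP\Div\Big(\sum_\xi g_\xi^2a_\xi^2\,\xi\otimes\xi+R_{\rm osc}+R_{\rm acc}+R_{\rm lin}+R_{\rm vis}+R_{\rm cor}\Big),
\end{equation}
where
\begin{align*}
R_{\rm osc}&=\sum_\xi g_\xi^2\,\mathcal B\big(\xi\cdot\nabla a_\xi^2,\ (\mu^2(b^2)^\lambda-1)\xi\big),\\
R_{\rm acc}&=\sum_\xi\mu^2g_\xi^2\big(\cR(T^\lambda\nabla a_\xi)-a_\xi T^\lambda\big),\\
R_{\rm lin}&=\sum_\xi\mu\,\cR\big(\partial_t(g_\xi a_\xi)W^\lambda+\partial_t(g_\xi a_\xi^2)(b^2)^\lambda\xi\big),\\
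R_{\rm vis}&=-\nabla\tilde f-\nabla^T\tilde f,\qquad\qquad R_{\rm cor}=f_2\otimes f_2-w^{(p)}\otimes w^{(p)}.
\end{align*}
Add \eqref{eqf1} and \eqref{eqf2}, and use \eqref{amp} and $\PP\nabla\varrho=0$. This gives \eqref{it1} with the stress
\[
R^2=(R-\bar R)+R_{\rm tem}+R_{\rm osc}+R_{\rm acc}+R_{\rm lin}+R_{\rm vis}+R_{\rm cor}+f_1\otimes f_1+2f_1\odot f_2 .
\]

\subsection{Verification of the estimate for $R^2$}
We use $\E g_\xi^2=1$ together with \eqref{bil}, \eqref{jet}, \eqref{wp}, \eqref{wc} and Lemma \ref{lem:prof}. They give
\[
\|R_{\rm osc}\|_1\le C_a\sigma^{-1},\qquad\|R_{\rm acc}\|_1\le C_aA^{-1/2},\qquad\|R_{\rm cor}\|_1\le C_aA^{-1/2}+o(1).
\]
Since $\lambda/\mu\le\sigma$ and $\E|g_\xi|\le\varepsilon$,
\[
\|R_{\rm vis}\|_1\le C_a\frac\lambda\mu\sum_\xi\E|g_\xi|\,\big(\|W\|_{W^{1,1}}+\|b^2\|_{W^{1,1}}\big)\le C_{a,A}\,\sigma\varepsilon .
\]
By Lemma \ref{lem:clock}(3) and \eqref{f1}, $\|R_{\rm tem}\|_1+\|f_1\otimes f_1\|_1\le C_{a,\varepsilon}2^{-J_1}$. By \eqref{jet}, $\|R_{\rm lin}\|_1=O(\mu^{-1})=o(1)$. Together with \eqref{cross}, these bounds give
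\[
\|R^2\|_1\le\frac\eta2+C_a(\sigma^{-1}+A^{-1/2})+C_{a,A}\,\sigma\varepsilon+C_{a,\varepsilon}2^{-J_1}+o(1).
\]
Choosing the parameters in the stated order makes this less than $\frac34\eta$. This proves \eqref{it3}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\emph{Proof of (1).} Let $v$ be given by Theorem \ref{thm:con}. By the observation after Definition \ref{def:rel}, $u=Z+v$ is a solution, and $\E\|v\|^2_{L^2([0,1];L^2)}=\|v\|_2^2<\infty$. For every $t$ we have $u(\cdot+t)=u\circ\theta_t$ almost surely. So the shift flow of $(u,B)$ is a factor of the flow $(\theta_t)$.

The flow $(\theta_t)$ is mixing. Indeed, two events that depend on increments over bounded intervals become independent after a long shift, and such events approximate all events. Thus $u$ is stationary and mixing, and in particular ergodic.

\medskip
\emph{Proof of (2).} Let $\varphi$ be a smooth divergence-free, mean-zero vector field with $\|\varphi\|_{L^2}=1$. Let $X(t)=\int_{t-1}^t\langle\varphi,\dif B_r\rangle$. For $L\in\N$ apply (1) with $\aleph=1$ and
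\[
U(t)=L\,(1+\tanh X(t))\,\varphi,
\]
and call the resulting solution $u_L$. Then
\[
L^{-1}\langle u_L(0),\varphi\rangle\longrightarrow1+\tanh X(0)\qquad\text{in }L^2(\Omega)\text{ as }L\to\infty .
\]
The limit is bounded and not constant, so it is not Gaussian. Limits in law of Gaussian variables are Gaussian. Hence $u_L(0)$ is not Gaussian for large $L$. Moreover $\E\langle u_L(0),\varphi\rangle=L+O(1)$, so the laws of $u_L(0)$ are pairwise different along a subsequence.

\medskip
\emph{Proof of (3).} Let $d=2$, $\fa<\frac13$ and $\beta=\frac13$, so that $Z=Z^1$. The definitions in \cite{LZ24} use the process
\[
z(t)=\int_{-\infty}^te^{(t-r)(\Delta-1)}(-\Delta)^{\fa/2}\dif B_r
\]
and its Wick square $z^{:2:}=\lim_{\epsilon\to0}(z_\epsilon\otimes z_\epsilon-\E[z_\epsilon\otimes z_\epsilon])$. For every $\kappa'>0$ these belong to $C(\R;C^{-\fa-\kappa'})$ and $C(\R;C^{-2\fa-\kappa'})$ respectively, and the limit holds locally uniformly in time, in probability \cite[Section 2.4]{LZ24}. The definitions require that $\bar v=u-z$ be adapted, belong to $L^2_{\rm loc}(\R;L^2)\cap C(\R;W^{1/3,6/5})$, and satisfy the time-integrated weak form of
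\begin{equation}\label{LZ}
\cL\bar v+\PP\Div\big(\bar v\otimes\bar v+2\bar v\odot z+z^{:2:}\big)=z .
\end{equation}
They further require that the law of $(\bar v,B)$ be shift invariant and ergodic.

We have $(\cL+1)(z-Z)=Q_0\zeta-Z$. The right hand side is stationary and belongs to $L^2(\Omega;C([0,1];H^{-1}))$. By the smoothing property of the heat semigroup, $z-Z\in C(\R;H^{1/2})$. Thus $\bar v=v-(z-Z)$ has the required regularity.

Multiplication extends continuously to $W^{1/3,6/5}\times C^{-\fa-\kappa'}$ when $\fa+\kappa'<\frac13$. Therefore
\[
u_\epsilon\otimes u_\epsilon-\E[z_\epsilon\otimes z_\epsilon]\longrightarrow\bar v\otimes\bar v+2\bar v\odot z+z^{:2:}
\]
in the sense of distributions, in probability. Definition \ref{def:sol}(2) now gives \eqref{LZ} in the sense of distributions. After testing in space, the nonlinearity is locally integrable in time and $\bar v$ is continuous. So the integrated form holds on every interval, almost surely. Finally, $(\bar v,B)$ is again a factor of $(\theta_t)$, and hence it is stationary and ergodic. \qed

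\appendix
\section{Building blocks}\label{app}

\begin{lemma}\label{lem:prof}
Let $\xi\in\R^d$ be a unit vector and let $A$ be large. There are a scalar $b$, a vector field $W$ and a symmetric matrix field $T$, all smooth and compactly supported in $\R^d$, such that
\[
\Div W=0,\qquad\xi\cdot\nabla W=\Div T,\qquad\|b\|_{L^2}=1,\qquad\|W-b\xi\|_{L^2}+\|b^2\|_{L^2}+\|T\|_{L^1}\lesssim A^{-1/2}.
\]
\end{lemma}

\begin{proof}
After a rotation we may assume that $\xi=e_1$. Fix $\Phi\in C_c^\infty(\R^d)$ with $\partial_2(\Delta-\partial_1^2)\Phi\not\equiv0$. Put $\Phi_A(x)=c_AA^{-1/2}\Phi(x_1/A,x_2,\dots,x_d)$, and define
\[
V=e_1\partial_2\Phi_A-e_2\partial_1\Phi_A,\qquad W=\Delta V,\qquad b=\partial_2\Delta\Phi_A,\qquad T=\partial_1(\nabla V+\nabla^TV).
\]
The constant $c_A>0$ is chosen so that $\|b\|_{L^2}=1$. It has a finite positive limit as $A\to\infty$. The two identities follow from $\Div V=0$. Every derivative of $\Phi_A$ of a fixed order is $O(A^{-1/2})$, each $\partial_1$ gains a further factor $A^{-1}$, and the support has volume $O(A)$. Hence $\|W-b\xi\|_{L^2}\lesssim A^{-1}$, $\|b^2\|_{L^2}\lesssim A^{-1/2}$ and $\|T\|_{L^1}\lesssim A^{-1/2}$.
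\end{proof}

\begin{lemma}\label{lem:clock}
Let $\varepsilon>0$ and $\nu\ge1$. There are scalar regular fields $\Theta_\xi$, $g_\xi=\partial_t\Theta_\xi$ and $h_\xi$, $\xi\in\Lambda$, which do not depend on $x$ and have the following properties.
\begin{enumerate}
\item $g_\xi g_{\xi'}=0$ for $\xi\ne\xi'$, $\E g_\xi^2=1$ and $\E|g_\xi|\le\varepsilon$.
\item $g_\xi(t)$ is independent of $\cF_{t-1/\nu}$.
\item $\partial_th_\xi=g_\xi^2-1-h_\xi$. For $r<\infty$ and $k\ge1$,
\[
\|h_\xi(0)\|_{L^r(\Omega)}\lesssim\nu^{-1/2},\qquad\|\partial_t^kh_\xi(0)\|_{L^r(\Omega)}\lesssim\nu^{k-1},
\]
with constants that depend on $\varepsilon,r,k$ but not on $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf b$ be a real two-sided Brownian motion obtained as one coordinate of $B$. Let $\omega_0\in C_c^\infty(0,1)$ have $L^2$-norm one, and put
\[
X(t)=\nu^{1/2}\int\omega_0(\nu(t-r))\,\dif\mathsf b_r .
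\]
This is a smooth stationary adapted Gaussian process, and the law of $X(\cdot/\nu)$ does not depend on $\nu$. The variables $X(0)$ and $\nu^{-1}\partial_tX(0)$ are independent and non-degenerate.

Choose non-zero $\Gamma_\xi\in C_c^\infty(\R)$ with disjoint supports, so small that $\mathbf P(X(0)\in\operatorname{supp}\Gamma_\xi)\le\varepsilon^2$. Put $\Theta_\xi=\nu^{-1}\Gamma_\xi(X)$, so that $g_\xi=\Gamma_\xi'(X)\,\nu^{-1}\partial_tX$. The law of $g_\xi(\cdot/\nu)$ does not depend on $\nu$. We multiply $\Gamma_\xi$ by a constant to achieve $\E g_\xi^2=1$. Then (1) follows from the Cauchy--Schwarz inequality. Property (2) holds because $g_\xi(t)$ depends only on the increments of $\mathsf b$ in $[t-1/\nu,t]$.

Define $h_\xi(t)=\int_0^\infty e^{-r}(g_\xi^2(t-r)-1)\dif r$, which solves the equation in (3). Split the integral into the pieces over $[l/\nu,(l+1)/\nu]$, $l\ge0$. The $l$-th piece is centered and has $L^r(\Omega)$-norm $O(\nu^{-1}e^{-l/\nu})$. The pieces with even $l$ are independent, and so are those with odd $l$. The Marcinkiewicz--Zygmund inequality gives, for $r\ge2$,
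\[
\|h_\xi(0)\|^2_{L^r(\Omega)}\lesssim\sum_{l\ge0}\nu^{-2}e^{-2l/\nu}\lesssim\nu^{-1}.
\]
The bounds on the derivatives follow by differentiating the equation for $h_\xi$.
\end{proof}

\end{document}
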